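\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,titlesec}

\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{3pt}{}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\mb}{m^{\operatorname{BMS}}}
\newcommand{\tmb}{\tilde m^{\operatorname{BMS}}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
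\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sS}{\mathsf{S}}

\title{The rate of mixing of frame flow for rank one locally symmetric spaces with finite Bowen-Margulis-Sullivan measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Winter proved that frame flow on $\Gamma\backslash G$ is mixing when $G$ is simple of rank one and $\Gamma$ is a Zariski dense discrete subgroup with finite Bowen-Margulis-Sullivan measure. We study the rate of mixing under the same hypotheses. Let $R(t)$ be the proportion of frames that avoid a fixed bounded open set for time $t$. We show that the correlation of two compactly supported H\"older functions is $R(t)$ times the product of their means. The error is negligible against every regular majorant of $R$, from arbitrarily slow to stretched exponential. Every convex rate in this range is attained by a subgroup of every $G$. For faster decay, up to and including exponential decay, the correlations and $R$ obey the same bounds up to a constant in the exponent. We also find the second term in the asymptotics of the Haar measure matrix coefficients.
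\end{abstract}

\section{Introduction}\label{sec1}

\subsection{Background and results.}
Applications of mixing to counting and equidistribution come with error terms only when the speed of mixing is known. For thin subgroups of rank one groups, mixing is known in much greater generality than its speed. This paper concerns the speed in that full generality.

Let $G$ be a connected simple linear Lie group of real rank one. Write $\tilde X=G/K$ for its symmetric space, scaled to have maximal curvature $-1$, and identify $\mathrm T^1\tilde X$ with $G/M$. Let $A=\{a_t\}$ be the subgroup that induces the geodesic flow. We assume that $M$ is connected, which excludes only the proper covers of $\operatorname{PSL}_2(\R)$ \cite[Lemma 2.4]{Win}. Let $\Gamma<G$ be discrete and torsion free, with critical exponent $\delta$, and let $\mb$ be the $M$ invariant Bowen-Margulis-Sullivan measure on $\Gamma\backslash G$. Throughout,
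\[ \mbox{$\Gamma$ is Zariski dense, and $\mb$ is finite and normalized to have mass one.} \]
Winter \cite[Theorem 1.1]{Win}, extending Babillot's theorem \cite{Bab} on the geodesic flow, proved that
\[ \Cor(\psi_1,\psi_2;t):=\int_{\Gamma\backslash G}\psi_1(ga_t)\psi_2(g)\,d\mb(g)-\mb(\psi_1)\,\mb(\psi_2) \]
tends to zero as $t\to\infty$ for all $\psi_1,\psi_2\in C_c(\Gamma\backslash G)$.

Exponential bounds have since been found for many geometrically finite groups. In real hyperbolic space they are due to Mohammadi-Oh \cite{MO} for large $\delta$, to Sarkar-Winter \cite{SW} for convex cocompact groups, and to Li-Pan \cite{LP} and Li-Pan-Sarkar \cite{LPS} in the presence of cusps; see also Kelmer-Khalil-Sarkar \cite{KKS}. In general rank one, Chow-Sarkar \cite{CS} treated convex cocompact groups, and Khalil \cite{Kh} treated the geodesic flow for all geometrically finite groups. Wu \cite{Wu} has recently considered frame flows on closed manifolds of variable curvature. However, Winter's theorem also covers many geometrically infinite groups \cite{Pe03,PS}, to which none of these results applies.

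We will see that for such groups the rate can be almost anything, and that it is governed by a single geometric function. Fix a relatively compact, $M$ invariant open set $\Omega\subset\Gamma\backslash G$ that meets $\supp\mb$, and put
\[ R(t)=R_\Omega(t):=\mb\{g: ga_s\notin\Omega\mbox{ for all }0\le s\le t\}. \]
By ergodicity $R(t)\to0$. We compare $R$ with the following class of functions.

\begin{definition}
A \emph{rate} of order $\vartheta\in(0,1]$ is a function $\omega=e^{-h}$, where $h:[0,\infty)\to(0,\infty)$ is continuous, non-decreasing and unbounded, and $h(t)/t^{\vartheta}$ is non-increasing. A rate is \emph{slow} if it has some order $\vartheta<1$.
\end{definition}

Only large $t$ matter, since $h$ can be made constant on an initial interval. Thus $1/\log\log t$, $t^{-\beta}$, $e^{-(\log t)^2}$ and $e^{-\beta t^{\vartheta}}$ (with $\beta>0$ and $\vartheta<1$) are slow rates, while $e^{-t/\log t}$ and $e^{-t}$ are rates of order one. Our main result is the following.

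\begin{theorem}[Rate of mixing of frame flow]\label{main}
Let $\omega$ be any slow rate with $R=O(\omega)$. For all compactly supported H\"older functions $\psi_1,\psi_2$ on $\Gamma\backslash G$ we have, as $t\to+\infty$,
\[ \int_{\Gamma\backslash G}\psi_1(ga_t)\psi_2(g)\,d\mb(g)=\mb(\psi_1)\,\mb(\psi_2)\,\bigl(1+R(t)\bigr)+o(\omega(t)). \]
\end{theorem}

Such an $\omega$ exists for every $\Gamma$, and no regularity is asked of $R$ itself. By fitting $\omega$ to $R$ we obtain a statement with no auxiliary function in it.

\begin{corollary}\label{dichotomy}
If $R(t)=O(e^{-t^\vartheta})$ for every $\vartheta<1$, then the correlations of compactly supported H\"older functions satisfy the same bounds. Otherwise there is a sequence of times $t\to\infty$ along which
\begin{equation}\label{ratio}
\frac{\Cor(\psi_1,\psi_2;t)}{R(t)}\longrightarrow\mb(\psi_1)\,\mb(\psi_2)
\end{equation}
for all compactly supported H\"older $\psi_1,\psi_2$. If $R$ is within constant factors of a slow rate, for instance if $0<R(t)=O(R(2t))$, then \eqref{ratio} holds as $t\to\infty$ without restriction.
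\end{corollary}

In general the sequence cannot be dispensed with; see the remark at the end of Section \ref{sec8}. We also prove a converse, and we cover the rates that are not slow.

\begin{theorem}\label{equiv}
Let $\omega$ be a rate and let $0<\alpha\le1$.
\begin{itemize}
\item[(a)] If $\omega$ is slow, then $R=O(\omega)$ if and only if $\Cor(\psi_1,\psi_2;\cdot)=O(\omega)$ for all $\psi_1,\psi_2\in C_c^\alpha(\Gamma\backslash G)$.
\item[(b)] In general, $R=O(\omega^c)$ for some $c>0$ if and only if there is $c'>0$ such that $\Cor(\psi_1,\psi_2;\cdot)=O(\omega^{c'})$ for all $\psi_1,\psi_2\in C_c^\alpha(\Gamma\backslash G)$.
\end{itemize}
\end{theorem}

The geometrically finite groups lie at the endpoint $\omega(t)=e^{-t}$ of (b); exponential recurrence is studied in \cite{GST}. For rates such as $e^{-t/\log t}$ we obtain only (b), and we do not know whether Theorem \ref{main} extends to them. The next result shows that the whole slow range is needed.

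\begin{theorem}\label{examples}
For every $G$ as above and every slow rate $\omega$ that is convex for large $t$, there is a free, discrete, Zariski dense subgroup $\Gamma<G$ with finite \textup{BMS} measure and $R\asymp\omega$. In particular $\Cor(\psi_1,\psi_2;t)\asymp\omega(t)$ for large $t$ whenever $\psi_1,\psi_2$ are compactly supported H\"older functions with positive means.
\end{theorem}

Finally, we refine the asymptotics of Roblin \cite{Rob} and Winter \cite[Theorem 1.4]{Win} for the Haar measure. Let $\delta_X$ be the volume entropy of $\tilde X$. The Haar and Burger-Roblin measures are normalized as in subsection \ref{ssbms}.

\begin{theorem}\label{haar}
In the setting of Theorem \ref{main},
\[ e^{(\delta_X-\delta)t}\int_{\Gamma\backslash G}\psi_1(ga_t)\psi_2(g)\,dm^{\operatorname{Haar}}(g)=m^{\operatorname{BR}}(\psi_1)\,m_*^{\operatorname{BR}}(\psi_2)\,\bigl(1+R(t)\bigr)+o(\omega(t)). \]
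\end{theorem}

The shape of Theorem \ref{main} comes from renewal theory. Sarig \cite{Sar} and Gou\"ezel \cite{Gou} proved formulas of this kind for maps. The closest result in continuous time is due to Melbourne-Terhesiu \cite{MT}. It concerns semiflows over a given Gibbs-Markov map with polynomial tails, under a Diophantine condition, for observables supported near the base, one of which is sufficiently smooth along the flow. Polynomial upper bounds for flows are proved in \cite{Mel,BBM}. Here we must construct the Markov structure, relate its tails to $R$, handle the compact fibers, and go well beyond polynomial rates at both ends. As far as we know, Theorem \ref{main} is new even for the geodesic flow on hyperbolic surfaces.

\subsection{Outline of the proof of Theorem \ref{main}.}
The geometric part of the argument constructs a small cross section inside $\Omega$ whose \emph{first} return map is a full shift on countably many elements of $\Gamma$. This adapts the construction of nice sets in complex dynamics \cite{RL}. A counting argument, related to those of Pit-Schapira \cite{PS}, then shows that the probability of avoiding the section for time $t$ is $R(t)+o(\omega(t))$.

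The analytic part is a renewal theorem for the resulting cocycle in $MA$. As in \cite{Mel}, we truncate the return times at a height $T$. We prove a Dolgopyat estimate \cite{Dol} for the truncated system in a strip of width proportional to $h(T)/T$, with constants independent of $T$. The non-integrability that we use is of the kind found in \cite{Win,SW,CS}. As in \cite{TZ,LPS}, a probabilistic estimate takes the place of a doubling property. When $T$ is a small multiple of $t$, the strip is so wide that the truncated system mixes much faster than $\omega(t)$. We then put the long returns back. Orbits with one long return produce the term $R(t)$, and orbits with more are negligible. Winter's theorem is used only to identify the leading constant.

\subsection{Organization of the paper.}
Section \ref{sec2} contains notation and some estimates on convolutions. The cross section is built in Section \ref{sec3}, and its return times are estimated in Section \ref{sec4}. Section \ref{sec5} proves the Dolgopyat estimate and Section \ref{sec6} the renewal theorem. In Section \ref{sec7} we deduce all the results above except Theorem \ref{examples}, which is proved in Section \ref{sec8}.

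\section{Preliminaries}\label{sec2}

\subsection{Notation.}
Let $o\in\tilde X$ and $v_0\in\mathrm T^1_o\tilde X$ be the base points fixed by $K$ and $M$. We write $|g|=d(o,go)$, and $g^\pm$ for the end points of the geodesic $ga_to$. The limit set of $\Gamma$ is $\Lambda$, and $\beta_\xi(x,y)=\lim_{z\to\xi}(d(x,z)-d(y,z))$ is the Busemann function. The letters $c,C$ denote positive constants that may change from line to line.

Put $L=MA$, with Lie algebra $\mathfrak l$. Let $N^+$ and $N^-$ be the expanding and contracting horospherical groups. Their Lie algebras split as $\mathfrak n^\pm=\mathfrak n_1^\pm\oplus\mathfrak n_2^\pm$, where $\Ad(a_t)=e^{\mp jt}$ on $\mathfrak n_j^\pm$ and $\mathfrak n_2^\pm=[\mathfrak n_1^\pm,\mathfrak n_1^\pm]$. The space $\mathfrak n^-\oplus[\mathfrak n_1^-,\mathfrak n_1^+]\oplus\mathfrak n^+$ is normalized by $\mathfrak l$ and $\mathfrak n_1^\pm$, so it is an ideal. Hence
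\begin{equation}\label{bracket}
[\mathfrak n_1^-,\mathfrak n_1^+]=\mathfrak l .
\end{equation}
We fix left invariant Riemannian metrics on $G$ and $N^\pm$, and a bi-invariant product metric on $L$. Let $B_r^\pm$ be the open $r$ ball about $e$ in $N^\pm$.

\subsection{Bruhat coordinates.}\label{ssbruhat}
For $g\in N^+LN^-$ write $g=\zeta_+(g)\zeta_0(g)\zeta_-(g)$. We regard $N^+$ and $N^-$ as subsets of $\partial\tilde X$ through $x\mapsto x^+$ and $n\mapsto n^-$. The action of $G$ on $N^+$ is then $g\cdot x=\zeta_+(gx)$, where defined. Put
\[ c_g(x)=\zeta_0(gx)\in Ma_{\tau_g(x)},\qquad\mbox{so that}\quad c_{gg'}(x)=c_g(g'\cdot x)\,c_{g'}(x). \]
For $\xi\ne x^+$ let $[\xi,x]$ be the element of $xN^-$ with backward end point $\xi$. Then
\begin{equation}\label{equivariance}
g\,[\xi,x]=[g\xi,g\cdot x]\,c_g(x).
\end{equation}
Every non-empty relatively open subset of $\Lambda$ is Zariski dense in $\partial\tilde X$. Indeed $\Lambda$ is Zariski dense \cite[Section 2.4]{Win}, finitely many translates of the subset cover $\Lambda$, and the flag variety is irreducible.

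\subsection{Bowen-Margulis-Sullivan measures.}\label{ssbms}
Our references here are \cite[Chapter 1]{Rob} and \cite[Section 2]{Win}. A $\Gamma$ invariant conformal density $\varsigma$ of dimension $s$ defines a measure $e^{s\beta_{g^\pm}(o,go)}d\varsigma_o(g^\pm)$ on each $N^\pm$ orbit in $G$. Two densities, $\varsigma$ for the backward and $\varsigma'$ for the forward end point, define a measure $\tilde m^{\varsigma,\varsigma'}$ on $G$, which descends to $m^{\varsigma,\varsigma'}$ on $\Gamma\backslash G$. Its conditional measures on $N^-$ orbits are those given by $\varsigma$, and the corresponding transverse measure depends only on $\varsigma'$. The same holds for $N^+$ with the roles exchanged. If $\sigma$ is the Patterson-Sullivan density and $\lambda$ is the $G$ invariant density, then
\[ \mb=m^{\sigma,\sigma},\quad m^{\operatorname{BR}}=m^{\sigma,\lambda},\quad m_*^{\operatorname{BR}}=m^{\lambda,\sigma},\quad m^{\operatorname{Haar}}=m^{\lambda,\lambda}. \]
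Let $\sigma^+$ and $\sigma_x^-$ be the measures that $\sigma$ defines on $N^+$ and on $xN^-$, the latter parametrized by $\xi\mapsto[\xi,x]$. In the coordinates $g=[\xi,x]l$ we have $d\tmb=d\sigma_x^-(\xi)\,d\sigma^+(x)\,dl$, and for $\gamma\in\Gamma$,
\begin{equation}\label{conformal}
d\sigma^+(\gamma\cdot x)=e^{-\delta\tau_\gamma(x)}d\sigma^+(x),\qquad d\sigma^-_{\gamma\cdot x}(\gamma\xi)=e^{\delta\tau_\gamma(x)}d\sigma_x^-(\xi).
\end{equation}

We use three standard facts. The first is the upper bound in the shadow lemma: the forward end points of the geodesics that pass within $\rho$ of $o$, and later within $\rho$ of $\gamma o$, have $\varsigma_o$ measure at most $C_\rho e^{-s|\gamma|}$. The second is that $\#\{\gamma\in\Gamma:|\gamma|\le t\}=O(e^{\delta t})$. The third is that the geodesic flow is conservative and ergodic for $\mb$ if $\mb$ is finite, or more generally if $\sum_\gamma e^{-\delta|\gamma|}=\infty$.

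\subsection{Tails of convolutions.}
Let $\omega=e^{-h}$ be a rate of order $\vartheta$. The definition gives, for $0\le s\le t$,
\begin{equation}\label{hineq}
h(t)-h(t-s)\le s\,\frac{h(t)}t\le h(s),\qquad h(t+s)\le h(t)+\vartheta h(s).
\end{equation}
Consequently, if $s_1$ is the largest of $s_1,\dots,s_k\ge0$, then
\begin{equation}\label{largest}
\omega(s_1)\le\omega(s_1+\dots+s_k)\prod_{j\ge2}e^{\vartheta h(s_j)}.
\end{equation}
If $\vartheta<1$, then $h(t)/t\to0$, so $\omega(t-s)/\omega(t)\to1$ for each fixed $s$.

For a finite positive measure $\nu$ on $[0,\infty)$, of mass $|\nu|$, put
\[ \|\nu\|_\omega=\sup_{t\ge0}\frac{\nu[t,\infty)}{\omega(t)},\qquad\langle\nu\rangle=\int e^{\vartheta h}d\nu,\qquad\nu^\#=\sum_{k\ge0}\nu^{*k}. \]
Since $\nu\{\omega\le y\}\le y\|\nu\|_\omega$, we have $\int e^{ch}d\nu\le C_c\|\nu\|_\omega$ for all $c<1$. We write $\nu_\omega$ for the measure with $\nu_\omega[t,\infty)=\omega(t)$. The next lemma is a form of Kesten's bound; see \cite{FKZ}.

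\begin{lemma}\label{conv}
Suppose that $\vartheta<1$. Then
\[ (\nu_1*\dots*\nu_k)[t,\infty)\le\omega(t)\sum_i\bigl\|\nu_i|_{[t/k,\infty)}\bigr\|_\omega\prod_{j\ne i}\langle\nu_j\rangle . \]
Moreover, if $\|\nu\|_\omega<\infty$ and $|\nu|<1$, then $\|\nu^\#\|_\omega<\infty$.
\end{lemma}

\begin{proof}
For the inequality, integrate first over the largest variable and use \eqref{largest}. For the second claim, choose $B$ with $y:=|\nu|+\int_{(B,\infty)}e^{\vartheta h}d\nu<1$. Since $h$ is subadditive, $\langle\nu^{*k}\rangle\le e^{\vartheta h(kB)}y^k$, which is less than one for some $k$. For this $k$ the inequality shows that $\sum_j\|\nu^{*kj}\|_\omega<\infty$. Now convolve with $\sum_{i<k}\nu^{*i}$.
\end{proof}

\begin{definition}
A finite measure $\nu$ on $[0,\infty)$ is \emph{tame} if $\int(s-t)_+\,d\nu(s)=O(\omega(t)^c)$, where we require $c=1$ when $\vartheta<1$ and allow any $c>0$ when $\vartheta=1$.
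\end{definition}

Measures with an exponential moment are tame. Tameness is unaffected by moving mass a bounded distance.

\begin{lemma}\label{tame}
Let $\nu,\nu'$ be tame. Then $\nu*\nu'$ is tame, and $\nu^\#$ is tame if $|\nu|<1$. We have $\int(1+s)e^{ch(s)}d\nu(s)<\infty$ for some $c>0$. If $\vartheta<1$, we may take $c=\vartheta$, and
\[ \nu[t,\infty)=O\bigl(\omega(t)h(t)/t\bigr)=o(\omega(t)). \]
\end{lemma}

\begin{proof}
Suppose that $\vartheta<1$. With $y=t/h(t)$, we have $y\,\nu[t,\infty)\le C\omega(t-y)\le Ce\,\omega(t)$ by \eqref{hineq}. This is the last claim. Let $\bar\nu$ be the measure $\nu(s,\infty)\,ds$. Tameness says exactly that $\|\bar\nu\|_\omega<\infty$. Since $sh'(s)\le h(s)$ almost everywhere, $\int se^{\vartheta h}d\nu\le\int(1+h)e^{\vartheta h}d\bar\nu<\infty$. The closure properties follow from Lemma \ref{conv} and the identities
\[ \overline{\nu*\nu'}=|\nu'|\,\bar\nu+\overline{\nu'}*\nu,\qquad\overline{\nu^\#}=(1-|\nu|)^{-1}\,\bar\nu*\nu^\# . \]
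Suppose that $\vartheta=1$. We have $\int_{[t,\infty)}s\,d\nu\le2\int(s-t/2)_+d\nu$ and $h(t/2)\ge h(t)/2$. So tameness is equivalent to the finiteness of $\int(1+s)e^{ch}d\nu$ for some $c>0$. This condition passes to convolutions by subadditivity of $h$. It passes to $\nu^\#$ once $c$ is so small that $\int e^{ch}d\nu<1$.
\end{proof}

\section{A Markov cross section}\label{sec3}

\subsection{Markers.}
Non-periodic vectors are dense in $\supp\mb$. After conjugating $\Gamma$ we may therefore assume that $v_0^\pm\in\Lambda$, and that $v_0$ projects to a non-periodic vector in $\Omega$.

\begin{definition}
Let $V\subset N^-$ and $U\subset N^+$ be small neighborhoods of $e$. We call $\gamma\in\Gamma$ a $(V,U)$ \emph{marker} of $g\in G$, or of its geodesic, if $g^-\in\gamma V$ and $g^+\in\gamma U$. In that case $ga_t\in\gamma[V,U]M$ for a unique $t$, the \emph{time} of the marker.
\end{definition}

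Fix a small $r>0$. Let $\Gamma^+$ be the set of $\gamma$ such that some geodesic has the $(B_{4r}^-,B_{4r}^+)$ markers $e$ and, later, $\gamma$. Since $v_0$ is not periodic and $\Gamma$ acts freely and properly, the minimal time between distinct $(B_{4r}^-,B_{4r}^+)$ markers of a geodesic tends to infinity as $r\to0$. We assume that it exceeds $100$.

Each $\gamma\in\Gamma^+$ equals $xnl(x'n')^{-1}$, where $x,x'\in N^+$ and $n,n'\in N^-$ are small and $l\in Ma_t$ with $t$ large. Since $l^{-1}nl$ is small as well,
\[ \gamma=x_\gamma l_\gamma n_\gamma\in N^+LN^-,\qquad l_\gamma=m_\gamma a_{t_\gamma}, \]
where $x_\gamma,n_\gamma\to e$ and $t_\gamma\to\infty$ uniformly as $r\to0$. For $x$ near $e$,
\begin{equation}\label{branch}
\gamma\cdot x=x_\gamma\,l_\gamma(n_\gamma\cdot x)l_\gamma^{-1},\qquad c_\gamma(x)=l_\gamma\,\zeta_0(n_\gamma x).
\end{equation}
So for small $r$ the following hold for all $\gamma\in\Gamma^+$.
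\begin{itemize}
\item The map $\gamma$ on $B_{4r}^+$, and likewise $\gamma^{-1}$ on $B_{4r}^-$, has Lipschitz constant at most $Ce^{-t_\gamma}\le1/10$. In particular its image has diameter less than $r$.
\item The maps $c_\gamma$ are uniformly Lipschitz on $B_{4r}^+$, and both $\tau_\gamma$ and $|\gamma|$ are within $1$ of $t_\gamma$.
\end{itemize}
We also take $r$ so small that $D:=\overline{B_{3r}^+}$ is geodesically convex and $[B_{4r}^-,B_{4r}^+]$ projects into $\Omega$.

\begin{proposition}\label{nice}
There are open sets $B_r^+\subset U\subset B_{2r}^+$ and $B_r^-\subset V\subset B_{2r}^-$ with the following property. If a geodesic has the $(V,U)$ markers $e$ and, later, $\gamma$, then $\gamma U\subset U$ and $\gamma^{-1}V\subset V$.
\end{proposition}

\begin{proof}
Consider the sets
\[ S_0=\{\gamma\in\Gamma^+:\gamma B_{3r}^+\subset B_{3r}^+,\ \gamma^{-1}B_{3r}^-\subset B_{3r}^-\}\ \subset\ S_1=\{\gamma\in\Gamma^+:\gamma^{-1}B_{4r}^-\cap B_{3r}^-\ne\emptyset\}. \]
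The first is a semigroup, and $\gamma^{-1}B_{4r}^-\subset B_{4r}^-$ for $\gamma\in S_1$. A \emph{chain} is a sequence of distinct elements $e=\gamma_0,\gamma_1,\dots,\gamma_k$ such that $\gamma_i\in S_1$ and $\gamma_iB_r^+$ meets $\gamma_{i-1}B_r^+$ for each $i\ge1$. We prove by induction on $k$ that all the sets $\gamma_iB_r^+$ of a chain lie in $B_{2r}^+$.

Choose $j\ge1$ with $|\gamma_j|$ minimal. We claim that $e,\gamma_j^{-1}\gamma_{j+1},\dots,\gamma_j^{-1}\gamma_i$ is a chain for $j\le i\le k$. Suppose that this is known for $i-1$. The inductive hypothesis gives $\gamma_{i-1}B_r^+\subset\gamma_jB_{2r}^+$, so there is a point in $\gamma_iB_r^+\cap\gamma_jB_{2r}^+$. The geodesic from $v_0^-$ to this point has both $\gamma_j$ and $\gamma_i$ as $(B_{4r}^-,B_{4r}^+)$ markers, at times within $2$ of $|\gamma_j|$ and $|\gamma_i|$. So $\gamma_i$ is the later one, and $\gamma_j^{-1}\gamma_i\in\Gamma^+$. Moreover $\gamma_i^{-1}\gamma_jB_{4r}^-$ contains $\gamma_i^{-1}B_{4r}^-$, which meets $B_{3r}^-$. Thus $\gamma_j^{-1}\gamma_i\in S_1$, and the claim follows. In the same way $e,\gamma_j^{-1}\gamma_{j-1},\dots,\gamma_j^{-1}\gamma_1$ is a chain. By induction $\gamma_1B_r^+,\dots,\gamma_kB_r^+$ all lie in $\gamma_jB_{2r}^+$. This set meets $B_r^+$ and has diameter less than $r$, which completes the induction.

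Let $U$ be the union of the sets $\gamma_iB_r^+$ over all chains with entries in $S_0\cup\{e\}$. If $\gamma\in S_0$ and $\gamma U$ meets $U$, then $\gamma U\subset U$: translate chains by $\gamma$, concatenate, and delete repetitions. Define $V$ in the same way, with time reversed. An element $\gamma$ as in the statement lies in $\Gamma^+$ and satisfies $\gamma U\cap U\neq\emptyset$ and $\gamma^{-1}V\cap V\ne\emptyset$. By the bound on diameters it lies in $S_0$, and the conclusion follows.
\end{proof}

\subsection{The first return map.}\label{ssreturn}
From now on markers are $(V,U)$ markers. Put
\[ S=\{w\in\Gamma^+:wU\subset U,\ w^{-1}V\subset V\}. \]
This is a subsemigroup of $S_0$, so it preserves $D$. Proposition \ref{nice} gives the \emph{Markov property}: if $\gamma$ is a marker of $g$, then the later markers are the $\gamma w$ with $w\in S$ and $g^+\in\gamma wU$, and the earlier ones are the $\gamma w^{-1}$ with $w\in S$ and $g^-\in\gamma w^{-1}V$.

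In particular, the factorizations of $w\in S$ correspond to the markers between $e$ and $w$ on any one geodesic from $V$ to $wU$. So $S$ is freely generated by the set $\cA$ of its indecomposable elements. We call elements of $\cA$ \emph{letters} and elements of $S$ \emph{words}. The sets $wU$, for $w\in\cA$, are disjoint, and by Poincar\'e recurrence they cover $U$ up to a $\sigma_o$ null set. The same is true of the sets $w^{-1}V$ in $V$.

The set $\Sigma=[V,U]M$ embeds in $\Omega$. Define $\Theta$ and $\tau$ almost everywhere on $U$ by $\Theta(w\cdot x)=x$ and $\tau(w\cdot x)=\tau_w(x)$ for $w\in\cA$. By \eqref{equivariance}, $\tau(x)$ is the first return time of $[\xi,x]$ to $\Sigma$. The function $\varphi(x)=\sigma_x^-(V)$ is smooth and positive on $D$. Let $\mu=\bar\tau\,\varphi\,\sigma^+|_U$, with the constant $\bar\tau$ chosen to make $\mu$ a probability measure. By ergodicity almost every orbit crosses $\Sigma$. Therefore $\bar\tau=\int\tau\,d\mu$, and the measure of the frames that avoid $\Sigma$ for time $t$ is
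\begin{equation}\label{kac}
R_\Sigma(t)=\bar\tau^{-1}\int(\tau-t)_+\,d\mu .
\end{equation}

For $w\in S$ and $x\in D$ put
\[ p_w(x)=e^{-\delta\tau_w(x)}\frac{\varphi(w\cdot x)}{\varphi(x)}=\frac{\sigma_x^-(w^{-1}V)}{\sigma_x^-(V)} . \]
The two expressions agree by \eqref{conformal}. We have $\sum_{w\in\cA}p_w=1$ and $d\mu(w\cdot x)=p_w(x)d\mu(x)$. Also $p_w\asymp e^{-\delta t_w}$, and the functions $\log p_w$ are uniformly Lipschitz. Almost every $x\in U$ has an itinerary $w_1,w_2,\dots\in\cA$, defined by $x\in w_1\cdots w_jU$ for all $j$. Given any initial segment of the itinerary, the $\mu$ probability that the next letters spell $w$ is comparable to $e^{-\delta t_w}$. For a letter $w$ put $\ell_w=\lfloor t_w\rfloor-1$, so that $0\le\tau_w-\ell_w\le3$, and let $\ell$ be the function equal to $\ell_w$ on $wU$.

\begin{lemma}\label{gap}
Let $\cP f(x)=\sum_{w\in\cA}p_w(x)f(w\cdot x)$ and $P_0f=\int f\,d\mu$. Then $\|\cP^n-P_0\|\le Ce^{-cn}$ on $C^\alpha(D)$.
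\end{lemma}

\begin{proof}
We have $\|\cP^nf\|_{C^\alpha}\le C\|f\|_\infty+e^{-\alpha n}\|f\|_{C^\alpha}$, so $\cP$ is power bounded and quasi-compact \cite{Hen}. Suppose that $\cP f=zf$ with $|z|=1$, and let $x$ maximize $|f|$. Then $f(w\cdot x)=z^nf(x)$ for all words of $n$ letters. Hence $z^nf(y)=\cP^nf(y)=z^nf(x)+o(1)$ for every $y$, and $f$ is constant. Since $\mu$ is $\cP$ invariant, the lemma follows.
\end{proof}

\section{Return times to the cross section}\label{sec4}

From here until the end of subsection \ref{ssmain} we fix a rate $\omega$ of order $\vartheta\le1$ with $R_\Omega=O(\omega)$.

\subsection{Counting segments that avoid an open set.}
For $\cN\subset\Gamma$ let $\nu_\cN$ be the measure on $[0,\infty)$ that places mass $e^{-\delta|\gamma|}$ at $|\gamma|$ for each $\gamma\in\cN$. For $O\subset\mathrm T^1\tilde X$ and $\rho>0$ let $\cN(O,\rho)$ be the set of $\gamma\in\Gamma$ for which some orbit segment of the geodesic flow runs from $\bar B(o,\rho)$ to $\bar B(\gamma o,\rho)$ without meeting $\Gamma O$. We write $R_O$ for the function $R$ attached to the image of $O$, and $O_\rho=\mathrm T^1B(o,\rho)$.

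\begin{lemma}\label{count}
Let $O'\subset\mathrm T^1\tilde X$ be a bounded open set meeting $\supp\tmb$, and suppose that $O$ contains the $\epsilon$ neighborhood of $O'$ for some $\epsilon>0$. For each $\rho$ there is $C$ such that
\[ \int(s-t-C)_+\,d\nu_{\cN(O,\rho)}(s)\le CR_{O'}(t)\qquad(t\ge0). \]
In particular $\nu_{\cN(O,\rho)}$ is finite.
\end{lemma}

\begin{proof}
Choose open sets $V',U'\subset\partial\tilde X$ that meet $\Lambda$ and have disjoint closures, such that every geodesic from $V'$ to $U'$ meets $O'$. Choose a finite set $\Phi\subset\Gamma$ with $\Lambda\subset\Phi U'\cap\Phi V'$. For all but finitely many $\gamma\in\Gamma$ there are $g,g'\in\Phi$ with
\[ \gamma g'U'\subset gU'\quad\mbox{and}\quad gV'\subset\gamma g'V'. \]
Indeed, any infinite sequence in $\Gamma$ has a subsequence along which $\gamma o$ converges to a point of some $gU'$ and $\gamma^{-1}o$ to a point of some $g'V'$. The convergence property of the boundary action then gives both inclusions eventually.

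Let $\gamma\in\cN(O,\rho)$ be such an element. Parametrize the geodesics from $gV'$ to $\gamma g'U'$ so that they are closest to $o$ at time zero. They meet $gO'$ at time $O(1)$ and $\gamma g'O'$ at time $|\gamma|+O(1)$. By negative curvature, during a time interval $[C_1,|\gamma|-C_1]$ they stay $\epsilon$ close to the segment that defines $\gamma$, and so they avoid $\Gamma O'$. Let $E_\gamma$ be the set of their tangent vectors at times in $[C_1,|\gamma|-C_1-t]$. These vectors avoid $\Gamma O'$ for time $t$. Since $\sigma_o(\gamma g'U')\ge ce^{-\delta|\gamma|}$,
\[ \tmb(E_\gamma)\ge ce^{-\delta|\gamma|}(|\gamma|-2C_1-t)_+ . \]
If $v\in\gamma_0E_\gamma$ with $\gamma_0\in\Gamma$, then $\gamma_0o$ is within bounded distance of the last visit of the orbit of $v$ to $\Gamma O'$, and $\gamma_0\gamma o$ is within bounded distance of the next visit. So the sets $\gamma_0E_\gamma$ have bounded multiplicity, and the lemma follows by summing over $\gamma$.
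\end{proof}

\begin{proposition}\label{avoid}
For every neighborhood $O$ of $v_0$ and every $\rho$, the measure $\nu_{\cN(O,\rho)}$ is tame.
\end{proposition}

\begin{proof}
Increasing $\rho$, we may assume that $O_\rho$ contains the unit neighborhood of a bounded open set that projects onto $\Omega$. Put $\cN=\cN(O,\rho)$ and $\mathcal E=\cN(O_\rho,\rho)$. By Lemma \ref{count}, $\nu_\cN$ is finite and $\nu_{\mathcal E}$ is tame.

Given $B$, let $\cN_B\subset\cN$ be defined by those segments that never stay outside $\Gamma\bar B(o,\rho)$ for longer than $B$. Such a segment can be cut at visits to $\Gamma\bar B(o,\rho)$ into pieces of prescribed length, up to an error depending on $B$. This gives
\[ \nu_{\cN_B}[k(t+C_B),\infty)\le\bigl(e^{4\delta\rho}\,\nu_{\cN_B}[t,\infty)\bigr)^k . \]
The quantity in brackets is less than one for large $t$, so $\nu_{\cN_B}$ has an exponential moment.

Now cut the segment of any $\gamma\in\cN$ at the ends of its excursions longer than $B$. This writes $\gamma$ as an alternating product of $k+1$ elements of $\cN_B$ and $k$ elements of $\mathcal E_B=\{\gamma'\in\mathcal E:|\gamma'|\ge B-2\rho\}$. The sum of their lengths lies between $|\gamma|$ and $|\gamma|+4\rho(k+1)$. So, with $C_0=e^{4\delta\rho}$, every non-decreasing $f\ge0$ satisfies
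\[ \int f\,d\nu_\cN\le C_0\int f\,d\bigl(\nu_{\cN_B}*(C_0\,\nu_{\mathcal E_B}*\nu_{\cN_B})^\#\bigr). \]
Choose $B$ with $C_0|\nu_{\mathcal E_B}||\nu_\cN|<1$ and apply Lemma \ref{tame}.
\end{proof}

\subsection{Comparison of $R_\Sigma$ and $R_\Omega$.}\label{ssunmarked}
Fix a large $\rho_0$. Call $\gamma\in\Gamma$ \emph{unmarked} if some geodesic segment from $\bar B(o,\rho_0)$ to $\bar B(\gamma o,\rho_0)$ has no marker in its interior. Let $\nu_0$ be the measure $\nu_\cN$ for the set of unmarked elements. It is tame, by Proposition \ref{avoid} with $O=\Sigma a_{(-1,1)}$. Letters are unmarked. Hence the law of $\ell$ under $\mu$ is tame, and there is $c_1>0$ with
\begin{equation}\label{moment}
\sum_{w\in\cA}e^{-\delta\ell_w}\,\ell_w\,e^{c_1h(\ell_w)}<\infty .
\end{equation}

\begin{lemma}\label{compare}
If $\vartheta<1$, then $0\le R_\Sigma(t)-R_\Omega(t)=o(\omega(t))$.
\end{lemma}

\begin{proof}
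The difference is the measure of the frames $[\xi,x]ma_s$, with $0<s<\tau(x)-t$, such that $[\xi,x]a_{s'}$ lies over $\Omega$ for some $s'\in[s,s+t]$. The first letter of $x$ is then a product $\gamma\gamma'$ of unmarked elements with $|\gamma|=s'+O(1)$ and $|\gamma'|=\tau(x)-s'+O(1)$. Given $\gamma,\gamma'$ and $x$, the variable $s$ is confined to an interval of length $\min(|\gamma|,|\gamma'|)+O(1)$. So the difference is at most
\[ C\int(1+u)\;\nu_0\bigl[\max(u,t-C-u),\infty\bigr)\,d\nu_0(u). \]
By Lemma \ref{tame} and \eqref{largest}, this is $o(\omega(t))\int(1+u)e^{\vartheta h(u)}d\nu_0(u)=o(\omega(t))$.
\end{proof}

\section{Cancellation for the truncated system}\label{sec5}

\subsection{Non-integrability.}
The next lemma is a quantitative, infinitesimal form of the density of Winter's transitivity group.

\begin{lemma}\label{nli}
There are $c_0,C>0$ and words $v^1,\dots,v^J$, with a common number $n_1$ of letters, such that for every large $n_0$ there are words $w^1,\dots,w^J$ of $n_0$ letters with the following property. Let $u\in S$ satisfy $r_u:=e^{-t_u}\le c_0$, and let $x_j\in uv^j\cdot D$ for $1\le j\le J$. Then
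\[ c_{w^i}(x_1)^{-1}c_{w^i}(x_j)=\exp Z_{ij},\qquad|Z_{ij}|\le Cr_u, \]
and the convex hull of the vectors $\pm(Z_{ij}-Z_{1j})$ contains the ball of radius $c_0r_u$ in $\mathfrak l$.
\end{lemma}

\begin{proof}
For $n\in\overline{B_{3r}^-}$ and $x\in D$, let $X(n,x)\in\mathfrak n_1^+$ and $Y(n,x)\in\mathfrak n_1^-$ be the first components of $\log\zeta_+(nx)$ and $\log\zeta_-(nx)$. Write $x_j=u\cdot y_j$. By \eqref{branch},
\[ x_1^{-1}x_j=\exp\bigl(r_uW_j+O(r_u^2)\bigr),\qquad W_j=\Ad(m_u)\bigl(X(n_u,y_j)-X(n_u,y_1)\bigr), \]
and $c_w(x_1)^{-1}c_w(x_j)=\zeta_0\bigl(\zeta_-(n_wx_1)\,x_1^{-1}x_j\bigr)$ for every word $w$. The derivative at $e$ of $x\mapsto\zeta_0(nx)=\zeta_0(nxn^{-1})$ is the $\mathfrak l$ component of $\Ad(n)$. Therefore
\begin{equation}\label{Zij}
Z_{ij}=r_u\,[Y(n_{w^i},x_1),W_j]+O(r_u^2),
\end{equation}
uniformly in all the words involved.

For fixed $n$ the map $X(n,\cdot)$ is a rational submersion. So it sends the Zariski dense set $U\cap\Lambda$ to a set that affinely spans $\mathfrak n_1^+$. Spanning is an open condition. By compactness there are $y^1,\dots,y^J\in U\cap\Lambda$ such that the $X(n,y^j)$ affinely span for every $n\in\overline{B_{3r}^-}$. Likewise, increasing $J$, there are $n^1,\dots,n^J$ with inverses in $V\cap\Lambda$ such that the $Y(n^i,x)$ affinely span $\mathfrak n_1^-$ for every $x\in D$. By \eqref{bracket} and compactness, the convex hull of the vectors
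\[ \pm\bigl[Y(n^i,x)-Y(n^1,x),\ \Ad(m)\bigl(X(n,y^j)-X(n,y^1)\bigr)\bigr] \]
contains a fixed ball about $0$ for all $x$, $n$ and $m\in M$. This persists under small perturbations of the $y^j$ and $n^i$.

Points with an infinite itinerary are dense in $U\cap\Lambda$, so we can choose $v^j$ with $v^j\cdot D$ as close to $y^j$ as we like. In the same way, since $n_w^{-1}=w^{-1}v_0^-$ as a boundary point, we can make $n_{w^i}$ close to $n^i$ by prescribing a fixed number of final letters of $w^i$. The lemma now follows from \eqref{Zij}.
\end{proof}

\subsection{The Dolgopyat estimate.}
Fix $\alpha\in(0,1]$ and $\kappa>0$. We say that a unitary representation $(\pi,\cH)$ of $L$ has \emph{frequency} $Q\ge2$ if
\[ \kappa Q\|v\|\le\max_{Z\in\mathfrak l,\,|Z|=1}\|d\pi(Z)v\|\le Q\|v\|\qquad\mbox{for all }v\in\cH. \]
On $C^\alpha(D,\cH)$ we use the norm $\|f\|_Q=\|f\|_\infty+Q^{-\alpha}[f]_\alpha$, where $[f]_\alpha$ is the H\"older seminorm.

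Let $T$ be a large integer and put $\bar\eta=c_1h(T)/T$. A letter $w$ is \emph{short} if $\ell_w\le T$, and a word is short if all its letters are. Short letters satisfy $\bar\eta\ell_w\le c_1h(\ell_w)$, so \eqref{moment} gives
\begin{equation}\label{weights}
\sum_{w\in\cA\ \mathrm{short}}p_w(x)e^{\eta\tau_w(x)}\le1+C|\eta|\qquad(|\eta|\le\bar\eta).
\end{equation}
For real $\eta$ define
\[ \cM f(x)=\sum_{w\in\cA\ \mathrm{short}}p_w(x)\,e^{\eta\tau_w(x)}\,\pi(c_w(x))^{-1}f(w\cdot x). \]

\begin{proposition}\label{dolgopyat}
There are $c,C>0$ such that, for all large $T$, all $|\eta|\le c\bar\eta$, and all representations of any frequency $Q\geq 2$,
\[ \sum_{n\ge0}\|\cM^n\|_Q\le CQ^{C|\eta|}\log Q . \]
\end{proposition}

\begin{proof}
Assume that $|\eta|\le\bar\eta/2$. We will choose constants $E$, $n_0$, $\epsilon_1$, $T_1$ and $\epsilon$, in this order. None of them depends on $T$, $\eta$ or $\pi$. Until the last paragraph of the proof, the constants denoted $C$ do not depend on $T_1$.

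\medskip\noindent\emph{Step 1: majorants.}
Call a pair of Lipschitz functions $f:D\to\cH$ and $H:D\to(0,\infty)$ \emph{admissible} if $\|f\|\le H$ and the pointwise Lipschitz constants of $f$ and $H$ are at most $EQH$. For short words $w$ of $n_0$ letters put $H_w(x)=p_w(x)e^{\eta\tau_w(x)}H(w\cdot x)$, and set
\[ f'=\cM^{n_0}f,\qquad\bar H=\sum_wH_w,\qquad H'=\tfrac12\bigl(\bar H+\|f'\|\bigr). \]
The pointwise Lipschitz constants of $f'$ and $\bar H$ are at most $C(1+Ee^{-n_0})Q\bar H$, with $C$ independent of $n_0$. Also $\|f'\|\le H'$ and $\bar H\le2H'$. So $(f',H')$ is admissible if $E=4C$ and $n_0$ is large.

\medskip\noindent\emph{Step 2: cancellation.}
Take the words of Lemma \ref{nli}. The $w^i$ are short when $T$ is large. Put $t_Q=\log(Q/\epsilon_1)$, and call a word $u$ \emph{good} if $t_Q\le t_u\le t_Q+T_1+3$. We claim that for each good $u$ there is $j$ such that
\begin{equation}\label{cancel}
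\bar H(x)-\|f'(x)\|\ge\epsilon\min_iH_{w^i}(x)\qquad\mbox{for all }x\in uv^j\cdot D .
\end{equation}
Suppose instead that \eqref{cancel} fails at a point $x_j\in uv^j\cdot D$ for every $j$. Put $e_j=f'(x_j)/\|f'(x_j)\|$ and $f_w(x)=\pi(c_w(x))^{-1}(f/H)(w\cdot x)$, so that $\|f_w\|\le1$. At $x_j$ we have
\[ \bar H-\|f'\|=\sum_wH_w\bigl(1-\operatorname{Re}\langle f_w,e_j\rangle\bigr). \]
Hence $\|f_{w^i}(x_j)-e_j\|\le\sqrt{2\epsilon}$ for all $i,j$. The function $f/H$ is $2EQ$ Lipschitz, and $w^iu\cdot D$ has diameter $O(e^{-n_0}r_u)$. It follows that
\[ e_j=e_1-d\pi(Z_{ij})e_1+O\bigl(\sqrt\epsilon+Ee^{-n_0}Qr_u+(Qr_u)^2\bigr). \]
Subtract the same equation with $i=1$. Lemma \ref{nli} and the definition of frequency give
\[ c_0\kappa\,Qr_u\le C\bigl(\sqrt\epsilon+Ee^{-n_0}Qr_u+(Qr_u)^2\bigr), \]
with $C$ independent of $n_0$. But $\epsilon_1e^{-T_1-3}\le Qr_u\le\epsilon_1$. So this is impossible if $n_0$ is large, $\epsilon_1$ is small, and $\epsilon$ is small in terms of $T_1$. The claim follows.

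Let $Z\subset U$ be the union of the sets $uv^jU$ so obtained. At each point of $Z$ we have $H'\le\bar H-\frac\epsilon2H_{w^i}$ for some $i$. By Cauchy-Schwarz and \eqref{weights} there is $\epsilon_2>0$, depending on $T_1$, such that
\[ H'(x)^2\le e^{C|\eta|}\bigl(1-\epsilon_2\one_Z(x)\bigr)\sum_wp_w(x)H(w\cdot x)^2, \]
the sum being over short words of $n_0$ letters. Starting from an admissible pair $(f,1)$ and iterating $n$ times, we obtain sets $Z_1,\dots,Z_n$ such that
\begin{equation}\label{iterate}
\int\|\cM^{n_0n}f\|^2d\mu\le e^{C|\eta|n}\int_{\{w_1\cdots w_{n_0n}\ \mathrm{short}\}}(1-\epsilon_2)^{\#\{k\le n\,:\,\Theta^{n_0k}x\in Z_k\}}\,d\mu(x).
\end{equation}
Here $w_1,w_2,\dots$ is the itinerary of $x$.

\medskip\noindent\emph{Step 3: most itineraries see many cancellations.}
Let $n\ge2t_Q+8$. For $k\le n/2$ let $j_k$ be the least $j>n_0k$ such that $u=w_{n_0k+1}\cdots w_j$ has $t_u\ge t_Q$. We have $|t_{uu'}-t_u-t_{u'}|\le1$ for all words, and $t_w\ge10$ for all letters. Three facts follow: $j_k\le n_0n$; the word $u$ is good if $\ell_{w_{j_k}}\le T_1$; and each $j$ equals $j_k$ for at most $\ell_{w_j}$ values of $k$.

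Call $j$ \emph{active} if $\ell_{w_j}\le T_1$ and $j=j_k$ for some $k\le n/2$, and attach to it the least such $k$. All this is determined by $w_1,\dots,w_j$. Given these letters, with probability at least $c$ the next $n_1$ letters spell the word that puts $\Theta^{n_0k}x$ in $Z_k$. If they do, call $j$ \emph{successful}. Let $n'$ and $n''$ be the numbers of active and of successful indices in one residue class modulo $n_1$. Successive conditioning gives
\[ \int(1-\epsilon_2)^{n''}(1-c\epsilon_2)^{-n'}d\mu\le1. \]
Hence the points with at least $n/(4T_1)$ active indices contribute at most $n_1e^{-c_2n}$ to the integral on the right of \eqref{iterate}, where $c_2>0$ depends on $T_1$.

Let $B$ be the sum of those $\ell_{w_j}$, for $j\le n_0n$, that lie in $(T_1,T]$. On the domain of integration, $B\le n/8$ implies that $\ell_{w_{j_k}}\le T_1$ for at least $n/4$ values of $k$, and so that at least $n/(4T_1)$ indices are active. It remains to bound $\mu(B>n/8)$. By \eqref{moment} and successive conditioning, $\int e^{\bar\eta B}d\mu\le e^{\epsilon_3\bar\eta n/16}$, where $\epsilon_3\to0$ as $T_1\to\infty$, uniformly in $T$. When $\epsilon_3\le1$, Markov's inequality and convexity give
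\[ \mu(B>n/8)\le\frac{e^{\epsilon_3\bar\eta n/16}-1}{e^{\bar\eta n/8}-1}\le\epsilon_3e^{-\bar\eta n/16}. \]
We have shown that for admissible $(f,1)$,
\begin{equation}\label{L2}
\int\|\cM^{n_0n}f\|^2d\mu\le e^{C|\eta|n}\bigl(\epsilon_3e^{-\bar\eta n/16}+n_1e^{-c_2n}\bigr).
\end{equation}

\medskip\noindent\emph{Step 4: from $L^2$ to the H\"older norm.}
By \eqref{weights} and the Lipschitz bounds of Section \ref{sec3},
\begin{equation}\label{LY}
\|\cM^kf\|_Q\le Ce^{C|\eta|k}\bigl(\|f\|_\infty+e^{-\alpha k}\|f\|_Q\bigr).
\end{equation}
Let $\|f\|_Q\le1$ and $k=n_0n$. In the sum that defines $\cM^kf$, replace $f(w\cdot x)$ by $f(w\cdot e)$. This changes $\cM^kf$ by at most $Ce^{C|\eta|n}Qe^{-\alpha n}$, and the new function forms an admissible pair with the constant $Ce^{C|\eta|n}$. So \eqref{L2} bounds the $L^2$ norm of $\cM^{2k}f$. By Cauchy-Schwarz, Lemma \ref{gap} and \eqref{LY}, we have on $D$
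\[ \|\cM^{3k}f\|^2\le e^{C|\eta|n}\,\cP^k\bigl(\|\cM^{2k}f\|^2\bigr)\le Ce^{C|\eta|n}\Bigl(\int\|\cM^{2k}f\|^2d\mu+Qe^{-cn}\Bigr). \]
One more application of \eqref{LY} gives
\[ \|\cM^{4k}\|_Q^2\le C_0e^{C_0|\eta|n}\bigl(\epsilon_3e^{-\bar\eta n/16}+Q^2e^{-c_3n}\bigr), \]
where $c_3>0$ depends on $T_1$ and $C_0$ does not.

Fix $T_1$ with $C_0\epsilon_3\le1/8$. Require $C_0|\eta|\le\min(\bar\eta/16,c_3/2)$; since $\bar\eta$ is bounded, this follows from $|\eta|\le c\bar\eta$ with $c$ small. If $n$ is a large multiple of $\log Q$, we get $\|\cM^{4k}\|_Q\le1/2$. By \eqref{LY} the powers below $4k$ have norm at most $CQ^{C|\eta|}$, and the proposition follows.
\end{proof}

\section{A renewal theorem}\label{sec6}

We consider real functions on $D\times L$, and write $F(x,m,s)$ for $F(x,ma_{-s})$. Put
\[ \cL_wF(x,l)=p_w(x)F(w\cdot x,c_w(x)l),\qquad\cL=\sum_{w\in\cA}\cL_w,\qquad\cU=\sum_{n\ge0}\cL^n . \]
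The operator $\cL_w$ delays the variable $s$ by $\tau_w$, and $\cL_{ww'}=\cL_{w'}\cL_w$. We write
\[ \langle F,F'\rangle_t=\int F(x,m,s+t)F'(x,m,s)\,d\mu\,dm\,ds,\qquad\overline F=\int F\,d\mu\,dm\,ds. \]
Fix $s_0$. Throughout this section $F$ and $F'$ vanish for $|s|>s_0$ and satisfy
\begin{equation}\label{norms}
\|F\|_{C^\alpha(D\times L)}\le1,\qquad\int\|F'(x,\cdot)\|_{L^2(L)}\,d\mu(x)\le1 .
\end{equation}
The function $\langle\cU F,F'\rangle_t$ vanishes for $t<-2s_0$ and is uniformly bounded on bounded intervals.

\begin{theorem}\label{renewal}
As $t\to\infty$, uniformly in $F$ and $F'$,
\[ \langle\cU F,F'\rangle_t=\begin{cases}\bar\tau^{-1}\,\overline F\,\overline{F'}\,\bigl(1+R_\Sigma(t)\bigr)+o(\omega(t))&\mbox{if }\vartheta<1,\\ \bar\tau^{-1}\,\overline F\,\overline{F'}+O(\omega(t)^c)\ \mbox{ for some }c>0&\mbox{if }\vartheta=1.\end{cases} \]
\end{theorem}

\subsection{Truncation.}
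We shorten the long letters and also smooth them. This preserves total mass and makes them harmless at high frequencies. Put
\[ \sS F(x,m,s)=F(x,m,s-1),\qquad\Pi F(x,m,s)=\int_M\int_0^1F(x,m',s-s')\,ds'\,dm' . \]
For integers $u$ let $\cK_u=\sum_{w\in\cA,\,\ell_w>u}\sS^{-\ell_w}\cL_w$. This operator delays $s$ by an amount between $0$ and $3$. Define
\[ \cL^T=\sum_{w\in\cA\ \mathrm{short}}\cL_w+\sS^T\Pi\cK_T,\qquad\cU^T=\sum_{n\ge0}(\cL^T)^n . \]
Telescoping gives $\cL-\cL^T=\sum_{u\ge T}\sS^u\cJ_u$, where $\cJ_T=(\sS-\Pi)\cK_T$ and $\cJ_u=(\sS-1)\cK_u$ for $u>T$. Iterating $\cU=\cU^T+\cU^T(\cL-\cL^T)\cU$, we get
\begin{equation}\label{expansion}
\langle\cU F,F'\rangle_t=\sum_{k\ge0}\ \sum_{u_1,\dots,u_k\ge T}K_{\mathbf u}(t-u_1-\dots-u_k),
\end{equation}
where $K_{\mathbf u}(s)=\langle\cU^T\cJ_{u_1}\cU^T\cdots\cJ_{u_k}\cU^TF,F'\rangle_s$. The sum is finite, because $K_{\mathbf u}(s)=0$ for $s<-2s_0$. Put
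\[ q_T=\tfrac12\mu(\ell>T),\qquad q_u=\mu(\ell>u)\ \ (u>T),\qquad\bar\tau_T=\bar\tau-\sum_{u\ge T}q_u, \]
and let $\phi(y)=(1+y^{-1/2})e^{-y}$.

\begin{proposition}\label{kernel}
For every sufficiently small $c>0$ there are constants $C_k$ with the following property. Let $T$ be large and $\eta=c\,h(T)/T$. If $k=0$, or if $\eta$ is small enough in terms of $k$, then for all $s\in\R$,
\[ \Bigl|K_{\mathbf u}(s)-\one_{s\ge0}\,(-1)^k\frac{q_{u_1}\cdots q_{u_k}}{\bar\tau_T^{\,k+1}}\,\overline F\,\overline{F'}\Bigr|\le C_k\,q_{u_1}\cdots q_{u_k}\,\phi\bigl(\eta(1+|s|)\bigr). \]
\end{proposition}

\begin{proof}
We may assume that $s\ge-2s_0$. Convolving with an approximate identity on $L$, we may also assume that $F$ is smooth in $s$ and involves finitely many eigenspaces of the Laplacian of $M$. The bounds below depend only on \eqref{norms}.

Take the Laplace transform $\int e^{-zs}F\,ds$. Our operators become holomorphic families of operators on $C^\alpha(D,L^2(M))$, which we mark with a subscript $z$. They respect the eigenspaces in $L^2(M)$, whose eigenvalues we denote by $\varpi^2$. Since $M$ is connected, $\varpi=0$ only on the constants. The transform of $K_{\mathbf u}$ is obtained by pairing with the transform of $F'$ at $-z$. We first invert on the line $\operatorname{Re}z=\eta$, where the series for $\cU_z^T$ converges in the supremum norm, and then move to $\operatorname{Re}z=-\eta$. Write $b=\operatorname{Im}z$, and let $b_0\le1/2$ be a small constant, less than every non-zero $\varpi$.

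\medskip\noindent\emph{Low frequencies.}
Suppose that $\varpi=0$, $|b|\le b_0$ and $|\operatorname{Re}z|\le\min(b_0,\bar\eta)$. We have $\cL_0^T=\cP$. By \eqref{moment} and dominated convergence, $\frac d{dz}\cL_z^T$ is bounded, and it converges in norm as $z\to0$ and $T\to\infty$. The limit $\mathcal D$ satisfies $P_0\mathcal DP_0=-\bar\tau P_0$. Put $\mathcal D_z=(\cL_z^T-\cP)/z$. Then
\[ 1-\cL_z^T=B_z\,(1-P_0+zP_0),\qquad B_z=1-\cP-\mathcal D_z\bigl(P_0+z(1-P_0)\bigr). \]
The operator $1-\cP-\mathcal DP_0$ is invertible on $\ker P_0$ by Lemma \ref{gap}, and it acts as $\bar\tau$ on the quotient. So we can fix $b_0$ such that $B_z^{-1}$ is uniformly bounded for large $T$. It follows that $\|\cU_z^T\|\le C/|z|$ and $\|\frac d{dz}\cU_z^T\|\le C/|z|^2$. Since $P_0B_0=\bar\tau_TP_0$, the pole of $\cU^T_z$ at $0$ has residue $P_0/\bar\tau_T$.

The family $(\cJ_u)_z$ vanishes at $z=0$. Its derivative $\cJ_u'$ has norm at most $Cq_u$, and $P_0\cJ_u'P_0=-q_uP_0$ at $z=0$. Hence the part $\hat K(z)$ of the transform of $K_{\mathbf u}$ with $\varpi=0$ has at most a simple pole at $0$, with residue
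\[ (-1)^kq\,\bar\tau_T^{-k-1}\,\overline F\,\overline{F'},\qquad q:=q_{u_1}\cdots q_{u_k}. \]
It satisfies $|\hat K(z)|\le C_kq/|z|$ and $|\hat K'(z)|\le C_kq/|z|^2$. Use the first bound for $|b|\le1/(1+|s|)$, and integrate by parts on the rest of $[-b_0,b_0]$. This gives
\[ \Bigl|\int_{-b_0}^{b_0}e^{(-\eta+ib)s}\hat K(-\eta+ib)\,db\Bigr|\le C_kq\,e^{-\eta s}\log\Bigl(2+\frac1{\eta(1+|s|)}\Bigr). \]

\medskip\noindent\emph{High frequencies.}
Let $L$ act on $L^2(M)$ by $(\pi_b(ma_t)v)(m')=e^{ibt}v(m^{-1}m')$, and on $L^2(\R,L^2(M))$ by the direct integral over $b$. For $Q=4,8,\dots$ let $\cH_Q$ be the spectral subspace where $Q/2<\sqrt{b^2+\varpi^2}\le Q$. Let $\cH_2$ be the subspace where $b_0<\sqrt{b^2+\varpi^2}\le2$. Then $\cH_Q$, and each of its fibers over $b$, has frequency $Q$ with $\kappa=b_0/(2\sqrt{\dim L})$.

On these spaces, and on each vertical line with $|\operatorname{Re}z|\le\eta$, the short letters give the operator $\cM$ of Section \ref{sec5}. The remaining term $\sS^T\Pi\cK_T$ has norm at most $Ce^{\eta T}q_T/Q$, and $e^{\eta T}q_T\to0$ by \eqref{moment}. For small $c$ and large $T$, Proposition \ref{dolgopyat} and a Neumann series therefore give
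\[ \|\cU^T\|_Q\le CQ^{C\eta}\log Q . \]
We also have $\|\cJ_u\|_Q\le Cq_u$. Applied in the fibers, these bounds show that $z=0$ is the only pole in the strip. By our assumption on $F$, they also justify moving the contour.

The function $e^{\eta s}F(x,\cdot)$ is within $CQ^{-\alpha}$, in $L^2$, of a function whose gradient has $L^2$ norm at most $CQ^{1-\alpha}$. So the component of its Fourier transform in $\cH_Q$ has norm $\|\cdot\|_Q$ at most $CQ^{-\alpha}$. By Cauchy-Schwarz and Plancherel, the high frequencies contribute at most
\[ C_kq\,e^{-\eta s}\sum_{Q=2,4,8,\dots}Q^{-\alpha}\bigl(Q^{C\eta}\log Q\bigr)^{k+1} \]
to the integral over $\operatorname{Re}z=-\eta$. The sum is bounded when $C(k+1)\eta\le\alpha/2$. This proves the proposition for $s\ge0$. For $-2s_0\le s<0$ the residue is absorbed in the error.
\end{proof}

\subsection{Putting back the long letters.}
We can now sum the expansion \eqref{expansion}.

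\begin{proof}[Proof of Theorem \ref{renewal}]
Suppose that $\vartheta=1$. Take $T=\lceil t+2s_0\rceil+1$. Only the term $k=0$ is present in \eqref{expansion}. We have $\phi(\eta(1+t))=O(\omega(t)^c)$ and $\bar\tau-\bar\tau_T=O(\omega(t)^c)$ for some $c>0$, as required.

Suppose that $\vartheta<1$. Fix a small $\epsilon>0$ and take $T=\lceil\epsilon t\rceil$. For large $t$ only terms with $k\le2/\epsilon$ are present. Also $\eta\to0$, while
\begin{equation}\label{wide}
\eta\ge c\,\epsilon^{\vartheta-1}\,\frac{h(t)}t\ge4\,\frac{h(t)}t .
\end{equation}
Let $\varkappa$ be the measure with mass $q_u/\bar\tau_T$ at each integer $u\ge T$. Since the law of $\ell$ is tame, $\|\varkappa\|_\omega\le C$, $\langle\varkappa\rangle\to0$, and $q_u\le C\omega(u)h(u)/u$.

The main terms in Proposition \ref{kernel} add up to $\overline F\,\overline{F'}\,\bar\tau_T^{-1}\sum_k(-1)^k\varkappa^{*k}[0,t]$. We have $\sum_k(-1)^k|\varkappa|^k=\bar\tau_T/\bar\tau$, so this equals
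\[ \overline F\,\overline{F'}\Bigl(\frac1{\bar\tau}+\frac{\varkappa(t,\infty)}{\bar\tau_T}\Bigr)+O\Bigl(\sum_{k\ge2}\varkappa^{*k}(t,\infty)\Bigr). \]
The last sum is $o(\omega(t))$ by Lemma \ref{conv}. By \eqref{kac},
\[ \bar\tau_T\,\varkappa(t,\infty)=\bar\tau R_\Sigma(t)+O(\mu(\ell\ge t-3))=\bar\tau R_\Sigma(t)+o(\omega(t)). \]
Since $\bar\tau_T\to\bar\tau$, we obtain the main term of the theorem.

The errors with a given $k$ add up to at most $C_k\int\phi(\eta(1+|t-u|))\,d\varkappa^{*k}(u)$. By \eqref{wide}, the range $u<t/2$ contributes $O(\omega(t)^2)$. This includes the case $k=0$. For $k\ge1$ and $u\ge t/2$, we single out the largest $u_i$ and use \eqref{largest}, \eqref{hineq} and \eqref{wide} to get
\[ \varkappa^{*k}\{u\}\le Ck^2\langle\varkappa\rangle^{k-1}\,\omega(u)\frac{h(u)}u\le Ck^2\langle\varkappa\rangle^{k-1}\,\omega(t)\frac{h(t)}t\,e^{\eta|t-u|/2}. \]
Since $\phi(y)e^{y/2}$ is integrable, this range contributes at most
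\[ C_k\langle\varkappa\rangle^{k-1}\,\omega(t)\,\frac{h(t)}{\eta t}\le C_k\langle\varkappa\rangle^{k-1}\epsilon^{1-\vartheta}\omega(t). \]
This is $o(\omega(t))$ for $k\ge2$. So the total error is at most $(C_1\epsilon^{1-\vartheta}+o(1))\,\omega(t)$, where $C_1$ does not depend on $\epsilon$. Let $\epsilon\to0$.
\end{proof}

\section{Mixing of the frame flow}\label{sec7}

\subsection{From the renewal theorem to correlations.}\label{ssmain}
We prove Theorem \ref{main} together with the forward implications of Theorem \ref{equiv}. We may assume that $\psi_1,\psi_2$ are real. Write $\psi_i(\Gamma g)=\sum_\gamma f_i(\gamma g)$ with $f_i\in C_c^\alpha(G)$. Then
\[ I(t):=\int\psi_1(ga_t)\psi_2(g)\,d\mb=\sum_{\gamma\in\Gamma}\int_Gf_2(g)f_1(\gamma^{-1}ga_t)\,d\tmb(g). \]
Constants, including the radius $\rho_0$ of subsection \ref{ssunmarked}, may now depend on $f_1$ and $f_2$.

\medskip\noindent\emph{First and last markers.}
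For a pair $(g,\gamma)$, let the \emph{first} marker be the earliest marker $\gamma_1$ of $g$ with $\beta_{g^-}(\gamma_1o,o)>0$. Let the \emph{last} marker be the latest marker $\gamma'$ with $\beta_{g^+}(\gamma'o,\gamma o)>0$. On the support of the integrand, these two Busemann functions equal $s+O(1)$ and $t-s+O(1)$ for a marker at time $s$. If the last marker precedes the first, then $\gamma$ is unmarked and $|\gamma|=t+O(1)$. By the shadow lemma, such pairs contribute $O(\nu_0[t-C,\infty))$.

For the other pairs write $\gamma'=\gamma_1w$ and $\gamma=\gamma_1w\gamma_2$, with $w\in S\cup\{e\}$. By the Markov property, the set of $g$ that give a triple $(\gamma_1,w,\gamma_2)$ has the form
\[ \{g:\ g^-\in\gamma_1V_{\gamma_1},\ g^+\in\gamma_1wU_{\gamma_2}\}, \]
where $V_{\gamma_1}\subset V$ depends only on $\gamma_1$ and $U_{\gamma_2}\subset U$ only on $\gamma_2$. Substitute $g=\gamma_1[\xi,w\cdot x]c_w(x)l$. By \eqref{equivariance} and \eqref{conformal}, the triple contributes
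\begin{multline}\label{triple}
\int_{U_{\gamma_2}}\int_L\int_{V_{\gamma_1}}f_2\bigl(\gamma_1[\xi,w\cdot x]c_w(x)l\bigr)\,f_1\bigl(\gamma_2^{-1}[w^{-1}\xi,x]la_t\bigr)\\ \times e^{-\delta\tau_w(x)}\,d\sigma^-_{w\cdot x}(\xi)\,dl\,d\sigma^+(x).
\end{multline}
Define functions on $D\times L$ by
\begin{align*}
F_{\gamma_1}(x,l)&=\frac1{\varphi(x)}\int_{V_{\gamma_1}}f_2(\gamma_1[\xi,x]l)\,d\sigma_x^-(\xi),\\
F'_{\gamma_2,w}(x,l)&=\one_{U_{\gamma_2}}(x)\,f_1\bigl(\gamma_2^{-1}[w^{-1}v_0^-,x]l\bigr).
\end{align*}
Suppose that the integrand of $F_{\gamma_1}$ is non-zero at $\xi$, $x$ and $l=ma_{-s}$. Then $s=|\gamma_1|+O(1)$. The geodesic of $\gamma_1[\xi,e]$ passes within bounded distance of $o$ at time $-s$, and has $\gamma_1$ as its first marker. So $\gamma_1$ is unmarked, and $\xi$ lies in a shadow of measure $O(e^{-\delta|\gamma_1|})$. Varying $x$ moves $[\xi,x]$ along an $N^+L$ orbit, and such orbits are not expanded in backward time. Therefore $\|F_{\gamma_1}\|_{C^\alpha}\le Ce^{-\delta|\gamma_1|}$.

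Similarly, if $f_1(\gamma_2^{-1}[\xi,x]ma_{-s})\ne0$ with $\xi\in V$ and $x\in U_{\gamma_2}$, then $\gamma_2$ is unmarked, $s=-|\gamma_2|+O(1)$, and $x$ lies in a shadow of measure $O(e^{-\delta|\gamma_2|})$. This expression is uniformly H\"older in $\xi$.

Let $\nu_1$ place mass $e^{-(\delta+\alpha)t_w}$ at $t_w$ for each $w\in S\cup\{e\}$. It has an exponential moment, because $\sum p_w=1$ over the words with a given number of letters. We have $d(w^{-1}\xi,w^{-1}v_0^-)\le Ce^{-t_w}$. So replacing $w^{-1}\xi$ by $w^{-1}v_0^-$ in all the terms \eqref{triple} costs $O((\nu_0*\nu_0*\nu_1)[t-C,\infty))$. Up to tails of tame measures, then,
\[ I(t)=\bar\tau^{-1}\sum_{\gamma_1,w,\gamma_2}\langle\cL_wF_{\gamma_1},F'_{\gamma_2,w}\rangle_t . \]
By Lemma \ref{tame} these tails are $o(\omega(t))$ if $\vartheta<1$, and $O(\omega(t)^c)$ if $\vartheta=1$.

\medskip\noindent\emph{Removing the dependence on $w$.}
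For a word $u$ let $\check u$ be $u$ without its first letter. Put $\Delta_{\gamma_2,u}=F'_{\gamma_2,u}-F'_{\gamma_2,\check u}$ and $\Delta_{\gamma_2,e}=F'_{\gamma_2,e}$. Then $|\Delta_{\gamma_2,u}|\le Ce^{-\alpha t_{\check u}}$, with the convention $\check e=e$, and $F'_{\gamma_2,w}$ is the sum of $\Delta_{\gamma_2,u}$ over all factorizations $w=w'u$. Summing over $w'$, we get
\[ \sum_{\gamma_1,w,\gamma_2}\langle\cL_wF_{\gamma_1},F'_{\gamma_2,w}\rangle_t=\sum_{\gamma_1,u,\gamma_2}\langle\cU F_{\gamma_1},\cL_u^*\Delta_{\gamma_2,u}\rangle_t . \]
Here $\cL_u^*\Delta$ is supported over $uU$ and is given by $\cL_u^*\Delta(u\cdot x,c_u(x)l)=\Delta(x,l)$.

Index the non-zero terms by $i=(\gamma_1,u,\gamma_2)$, and put
\[ t_i=|\gamma_1|+t_u+|\gamma_2|,\qquad y_i=Ce^{-\delta t_i-\alpha t_{\check u}} . \]
After translating both functions in $s$, the $i$th term becomes $y_i\langle\cU F_i,F_i'\rangle_{t-t_i}$, where $F_i,F_i'$ satisfy \eqref{norms} with a common $s_0$. Let $\nu_2$ place mass $y_i$ at $t_i$. Up to a constant factor and a bounded displacement it is dominated by $\nu_0^{*2}+\nu_0^{*3}*\nu_1$, so it is tame.

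\medskip\noindent\emph{Conclusion.}
Write $\langle\cU F_i,F_i'\rangle_s=b_i+E_i(s)$, where $b_i$ is the limit as $s\to\infty$. Suppose that $\vartheta<1$. By Theorem \ref{renewal}, $|E_i(s)|\le C\omega(s_+)$ for all $i$ and $s$. For fixed $i$ we have $R_\Sigma(t-t_i)-R_\Sigma(t)\le Ct_i\,\mu(\tau>t-t_i)=o(\omega(t))$, and so
\[ E_i(t-t_i)=b_iR_\Sigma(t)+o(\omega(t)). \]
When $t_i\le t/2$ we have $\omega(t-t_i)\le\omega(t)e^{\vartheta h(t_i)}$, so these terms can be summed by dominated convergence. The other terms contribute at most $C(\nu_2|_{(t/2,\infty)}*\nu_\omega)[t,\infty)$, which is $o(\omega(t))$ by Lemmas \ref{conv} and \ref{tame}. Thus
\[ I(t)=b\,(1+R_\Sigma(t))+o(\omega(t)) \]
for a constant $b$. The mixing theorem of \cite{Win} (or \cite{Bab} for $\operatorname{PSL}_2(\R)$) shows that $b=\mb(\psi_1)\mb(\psi_2)$. Together with Lemma \ref{compare}, this proves Theorem \ref{main}.

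If $\vartheta=1$, then $|E_i(t-t_i)|\le C\omega(t)^ce^{ch(t_i)}$ for all small $c$, and Lemma \ref{tame} gives $I(t)=b+O(\omega(t)^c)$. The exponent can be taken independent of $\psi_1$ and $\psi_2$. To see this, note that it depends on them only through the tameness exponent of $\nu_0$. Fix a neighborhood $O'$ of $v_0$ with compact closure in $O=\Sigma a_{(-1,1)}$. The connecting argument of Lemma \ref{count} shows that for every $\rho$, all but finitely many elements of $\cN(O,\rho)$ have an associated geodesic that avoids $\Gamma O'$ between two visits to $\Gamma O'$, at bounded distance from $o$ and $\gamma o$. Hence they lie in finitely many two sided translates of $\cN(O',2)$, and the tameness exponent of $\nu_{\cN(O',2)}$ works for every $\rho_0$. Since $\omega^c$ is a rate whenever $\omega$ is, both forward implications of Theorem \ref{equiv} follow.\qed

\begin{proof}[Proof of Corollary \ref{dichotomy}]
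The first case is immediate from Theorem \ref{main}. In the second case $R>0$, and there is $\vartheta<1$ such that $f(s)=(1-\log R(s))/s^\vartheta$ has lower limit zero at infinity. Put
\[ h(t)=t^\vartheta\inf_{0<s\le t}f(s)=\inf_{0<y\le1}y^{-\vartheta}\bigl(1-\log R(yt)\bigr). \]
The first expression shows that $h(t)/t^\vartheta$ is non-increasing. The second shows that $h$ is non-decreasing and unbounded. So $\omega=e^{-h}$ is a slow rate, and $R\le e\,\omega$. For each $n$ choose $t_n\le n$ with $f(t_n)\le\inf_{(0,n]}f+n^{-\vartheta}$. Then $t_n\to\infty$ and $\omega(t_n)\le R(t_n)$, so Theorem \ref{main} gives \eqref{ratio} along $t_n$.

If $R\asymp\omega$ for a slow rate, then Theorem \ref{main} gives \eqref{ratio} directly. Finally, suppose that $0<R(t)=O(R(2t))$. The function $h(t)=-\int_0^1\log R(2^yt)\,dy$ differs from $-\log R$ by a bounded amount, and $th'(t)$ is bounded. So $e^{-h}$ is a slow rate for large $t$.
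\end{proof}

\subsection{Changing the conditional measures.}\label{ssexchange}
The remaining arguments use a device from \cite[Chapter 3]{Rob}. Let $f$ be a bounded function supported in a compact set $K_0\subset G$. For a density $\varsigma$, let $\Phi^\varsigma f(g)$ be the integral of $f$ over $gN^-$ against the measure defined by $\varsigma$. Every $N^-$ orbit has positive mass for $\sigma$. So, normalizing a large bump function, we can find a smooth compactly supported $\chi\ge0$ with $\Phi^\sigma\chi=1$ on $K_0$. The function
\[ f^\flat=\chi\,\Phi^\varsigma f \]
satisfies $\Phi^\sigma f^\flat=\Phi^\varsigma f$, and hence $\tilde m^{\sigma,\varsigma'}(f^\flat)=\tilde m^{\varsigma,\varsigma'}(f)$. It is $\alpha$ H\"older if $f$ is. For $\psi\in C_c^\alpha(\Gamma\backslash G)$ and $t\ge0$, the function $\psi(ga_t)$ varies by $O(e^{-\alpha t})$ on bounded pieces of $N^-$ orbits. Therefore
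\begin{equation}\label{exchange}
\Bigl|\int\psi(ga_t)f\,d\tilde m^{\varsigma,\varsigma'}-\int\psi(ga_t)f^\flat\,d\tilde m^{\sigma,\varsigma'}\Bigr|\le Ce^{-\alpha t}\int\one_{K_1}(ga_t)\,|f|\,d\tilde m^{\varsigma,\varsigma'},
\end{equation}
where $K_1\subset\Gamma\backslash G$ is a compact neighborhood of $\supp\psi$.

\begin{proof}[Proof of Theorem \ref{haar}]
Apply \eqref{exchange} to $f=f_2$ and $\psi=\psi_1$, with $\varsigma=\varsigma'=\lambda$. By the shadow lemma and the bound on orbit growth, the integral on the right is $O(e^{(\delta-\delta_X)t})$. Right translation by $a_t$ multiplies $m^{\sigma,\lambda}$ by $e^{(\delta_X-\delta)t}$. So the left side of the theorem equals
\[ \int\psi_1(g)\,\psi_2^\flat(ga_{-t})\,dm^{\sigma,\lambda}(g)+O(e^{-\alpha t}), \]
where $\psi_2^\flat=\sum_\gamma f_2^\flat(\gamma\,\cdot)$. Now apply the analogue of \eqref{exchange} for $N^+$ and negative times to $f_1$. We get $\int\psi_1^\flat(ga_t)\psi_2^\flat(g)\,d\mb+O(e^{-\alpha t})$, where $\mb(\psi_1^\flat)=m^{\operatorname{BR}}(\psi_1)$ and $\mb(\psi_2^\flat)=m_*^{\operatorname{BR}}(\psi_2)$. Theorem \ref{main} finishes the proof.
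\end{proof}

\subsection{From correlations to return times.}
We prove the converse implications of Theorem \ref{equiv}. The argument does not use the cross section. Suppose that all correlations of $C_c^\alpha$ functions are $O(\omega)$. Replacing $\omega$ by a power in case (b), we may assume that $e^{-\alpha t}=O(\omega(t))$.

Let $W\ge0$ be a smooth $M$ invariant function supported in $\Omega$, with $\mb(W)>0$. Put
\[ E_u(g)=\exp\Bigl(-\int_0^uW(ga_{-s})\,ds\Bigr),\qquad\varrho(u)=\mb(E_u)\ge R(u). \]
By invariance of $\mb$ we have $p(u):=-\varrho'(u)=\mb(WE_u)$. Multiply the identity $1=E_t(ga_t)+\int_0^t(WE_u)(ga_u)\,du$ by $W(ga_t)$ and integrate. This gives
\begin{equation}\label{duhamel}
\mb(W)\,\varrho(t)=p(t)+\int_0^t\Cor(W,WE_u;t-u)\,du .
\end{equation}

We claim that $|\Cor(W,WE_u;s)|\le Cp(u)\omega(s)$. If $g,g'$ lie in a compact subset of $G$ and $g^-=g'^-$, then $|\log E_u(g)-\log E_u(g')|\le Cd(g,g')$ uniformly in $u$, because their backward geodesics converge exponentially. Let $e_u(\xi)$ be the value of $E_u$ at the vector based at $o$ with backward end point $\xi$. Then $e_u(\gamma\xi)\le C_\gamma e_u(\xi)$ for $\gamma\in\Gamma$, and $p(u)\ge c\int_{V'}e_u\,d\sigma_o$ for some open set $V'$ that meets $\Lambda$. Finitely many translates of $V'$ cover $\Lambda$, so $\int e_u\,d\sigma_o\le Cp(u)$.

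Write $W=\sum_\gamma f(\gamma\,\cdot)$ with $0\le f\in C_c^\infty(G)$. Parametrizing $N^-$ orbits by backward end points, we see from the last paragraph that $(fE_u)^\flat$, formed with $\varsigma=\sigma$, has Lipschitz norm at most $Cp(u)$. It is supported in a fixed compact set. The claim now follows from \eqref{exchange} and the uniform boundedness principle.

Insert the claim in \eqref{duhamel} and integrate by parts to get
\[ \varrho(t)\le C\Bigl(p(t)+\omega(t)+\int_0^t\bigl(\varrho(t-s)-\varrho(t)\bigr)\,d\nu_\omega(s)\Bigr). \]
Let $0<\epsilon\le1$, and suppose that $\varrho/\omega^\epsilon$ is unbounded. Then there are times $t\to\infty$ at which this function attains its maximum over $[0,t]$, and these maxima tend to infinity. At such times $\varrho(t-s)\le\varrho(t)e^{\epsilon(h(t)-h(t-s))}$, and so $p(t)\le\epsilon\varrho(t)h(t)/t$ by \eqref{hineq}. Dividing by $\varrho(t)$, we find
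\begin{equation}\label{record}
1\le C\Bigl(\epsilon\,\frac{h(t)}t+o(1)+\int_0^t\bigl(e^{\epsilon(h(t)-h(t-s))}-1\bigr)\,d\nu_\omega(s)\Bigr).
\end{equation}
The integral is at most $\int(e^{\epsilon h}-1)\,d\nu_\omega$. So \eqref{record} is false for small $\epsilon$, which proves (b).

For (a) take $\epsilon=1$. The integral over $[0,t/2]$ tends to zero by \eqref{largest} and dominated convergence. For the rest, integration by parts gives
\[ \int_{t/2}^t\omega(t-s)\,d\nu_\omega(s)=\omega(t/2)^2-\omega(0)\omega(t)+\int_0^{t/2}\omega(t-s)\,d\nu_\omega(s), \]
which is $o(\omega(t))$ for the same reasons. Since $h(t)/t\to0$, we again contradict \eqref{record}. This completes the proof of Theorem \ref{equiv}.\qed

\section{Groups with a prescribed rate of mixing}\label{sec8}

We prove Theorem \ref{examples} using infinitely generated Schottky groups. The idea of tuning a Schottky product to a critical parameter comes from \cite{DOP,Pe11}.

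\subsection{The construction.}
Take unit vectors $X_j\in\mathrm T_o\tilde X$ and lengths $s_j\ge s_*$, for $j\in\mathbb Z\setminus\{0\}$, with $X_{-j}=-X_j$ and $s_{-j}=s_j$. Let $g_j$ be the transvection of length $s_j$ along $X_j$. Suppose that $s_*$ is large and that the angles $\theta_{jk}=\angle(X_j,X_k)$ satisfy
\begin{equation}\label{angles}
\theta_{jk}\ge e^{-\min(s_j,s_k)/3}\qquad(j\ne k).
\end{equation}
In curvature at most $-1$, two points with Gromov product $y$ at $o$ subtend an angle at most $\pi e^{-y}$. So the half space $H_j=\{x:d(x,g_jo)\le d(x,o)\}$ is seen from $o$ within angle $\pi e^{-s_j/2}\le\theta_{jk}/4$ of $X_j$. The $H_j$ are therefore disjoint. By ping-pong, the $g_j$ generate a discrete free group $\Gamma$, a reduced word beginning with $g_j$ sends $o$ into $H_j$, and the complement of $\bigcup H_j$ lies in the Dirichlet domain at $o$. If $\gamma$ ends with $g_j^{-1}$ and $\gamma'$ begins with $g_k$, where $k\ne j$, then the angle bound gives
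\begin{equation}\label{junction}
|\gamma|+|\gamma'|-2\log(2\pi/\theta_{jk})\le|\gamma\gamma'|\le|\gamma|+|\gamma'| .
\end{equation}

Let $X_1,\dots,X_d$ be an orthonormal basis, and give $g_1,\dots,g_d$ a common length $s\ge s_*$, to be chosen later. The Zariski closure of $\Gamma$ contains all transvections along these $d$ axes, so $\Gamma$ is Zariski dense. Choose an arc $I$ of a great circle such that $I$, $-I$ and the $\pm X_1,\dots,\pm X_d$ are disjoint. Fix $s_*$ large in terms of these choices, and then fix $0<\delta<\min(1/4,1/s_*)$.

Let $\nu_n\ge e^{-\delta n/3}$ be a sequence with $\sum n\nu_n<\infty$, and let $n_*$ be large. For each $n\ge n_*$ in turn, we add $N_n=\lceil e^{\delta n}\nu_n\rceil$ \emph{long} generators of length $n$, with directions in $I$. Condition \eqref{angles} for the earlier generators excludes a subset of $I$ of length at most $\sum_{n\ge n_*}2N_ne^{-n/3}\le|I|/2$. So we can choose the new directions $|I|/(4N_n)$ apart and keep \eqref{angles}. As $2\delta<1$, for every $j$ the sum over the long generators of length $n$ and their inverses satisfies
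\[ \sum_{k\ne j}\theta_{jk}^{-2\delta}\le C\bigl(e^{2\delta n/3}+N_n\bigr)\le Ce^{\delta n}\nu_n . \]
Let $\Gamma_1$ be the group generated by the long generators, and let $\nu$ have mass $\nu_n$ at each $n\ge n_*$. By \eqref{junction} there is $C_1$, independent of $n_*$, such that
\begin{equation}\label{gammaone}
\sum_{\gamma\in\Gamma_1}e^{-\delta|\gamma|}f(|\gamma|)\le\int f\,d(C_1\nu)^\#\qquad\mbox{for non-decreasing }f\ge0 .
\end{equation}
We take $n_*$ so large that $C_1|\nu|$ is small.

\subsection{The critical exponent.}
A \emph{syllable} of a reduced word is either one of $g_1^{\pm1},\dots,g_d^{\pm1}$ or a maximal subword lying in $\Gamma_1$. By \eqref{junction}, lengths are additive across a junction of two syllables up to a constant that is independent of $s$, $s_*$ and $n_*$. In particular an element with $n$ syllables has length at least $n$.

Let $Z_n(s)$ be the sum of $e^{-\delta|\gamma|}$ over the elements with $n$ syllables. It is continuous in $s$, by dominated convergence. We have $Z_{n+n'}\le CZ_nZ_{n'}$. Inserting a suitable $g_i^{\pm1}$ between two words gives $Z_{n+n'+1}\ge e^{-\delta s}Z_nZ_{n'}$. Hence
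\[ P(s):=\inf_n\frac{\log(CZ_n)}n=\sup_n\frac{\log(e^{-\delta s}Z_n)}{n+1} \]
is continuous. Since $Z_n\ge(3e^{-\delta s})^n$, we have $P(s_*)>0$. For large $s$, \eqref{gammaone} gives $CZ_1<1$, and so $P(s)<0$. Choose $s$ with $P(s)=0$. Then $Z_n\asymp1$. The Poincar\'e series of $\Gamma$ therefore diverges at $\delta$ and converges at every larger exponent. So $\delta$ is the critical exponent, and the geodesic flow is conservative and ergodic.

\subsection{The return times.}
If $\gamma=\gamma'\gamma''$ is cut at a junction of syllables, then $\gamma'o$ lies within a fixed distance of $[o,\gamma o]$. Let $\rho$ exceed this distance by more than one, and let $\Omega$ be the image of $O_\rho$. For $\gamma\in\cN(O_\rho,\rho)$, every such point $\gamma'o$ must lie within bounded distance of $o$ or of $\gamma o$. So $\cN(O_\rho,\rho)\subset\Phi\Gamma_1\Phi$ for a finite set $\Phi$. Almost every vector outside $\Omega$ lies on a finite excursion from $\Omega$. The shadow lemma and \eqref{gammaone} now give
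\begin{equation}\label{upper}
R(t)\le C\int(u-t+C)_+\,d(C_1\nu)^\#(u).
\end{equation}
With $t=0$, this shows that $\mb$ is finite.

The first half of the segment $[o,g_jo]$ lies in the Dirichlet domain at $o$, and the second half lies in the one at $g_jo$. So all but finitely many long generators belong to $\cN(O_{\rho+1},\rho+1)$. By Lemma \ref{count}, for large $t$,
\begin{equation}\label{lower}
R(t)\ge c\int(u-t-C)_+\,d\nu(u).
\end{equation}

\begin{proof}[Proof of Theorem \ref{examples}]
Take $\nu_n=\omega(n-1)-2\omega(n)+\omega(n+1)+e^{-\delta n/3}$. Then $\int(u-t)_+\,d\nu\asymp\omega(t)$. So $R\asymp\omega$ by \eqref{upper}, \eqref{lower} and Lemma \ref{tame}. By Theorem \ref{main} the correlations behave as claimed. By Theorems \ref{equiv} and \ref{main}, the estimate $R\asymp\omega$ then holds for every choice of $\Omega$.
\end{proof}

\begin{remark}
The same construction shows that \eqref{ratio} need not hold along all times. Let $T_{j+1}=T_j^3$ with $T_1=n_*$, and take $\nu_n=e^{-\delta n/3}$ plus an extra mass $T_j^{-2}$ at each $T_j$. By \eqref{lower}, $R(T_j-C-1)\ge cT_j^{-2}$, so we are in the second case of Corollary \ref{dichotomy}.

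Fix $y>0$ and expand $\int(u-T_j-y)_+\,d(C_1\nu)^\#(u)$. The terms that use a later extra mass, or use the $j$th one at least twice, contribute $O(T_j^{-3})$. The terms that use neither the $j$th nor a later one have a bounded exponential moment of order $1/T_{j-1}$, so they contribute $o(T_j^{-2})$. The remaining terms contribute at most $T_j^{-2}$ times a quantity that tends to zero as $y\to\infty$. By \eqref{upper}, there is therefore $y'$ such that $R(t+y')/R(t)$ does not tend to one. Hence, for functions with non-zero means, \eqref{ratio} cannot hold along all times for both $\psi_1$ and $\psi_1(\cdot\,a_{y'})$.
\end{remark}

\end{document}
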